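\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,times}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\er}{\mathrm{e}}
\newcommand{\lap}{\lessapprox}
\newcommand{\ssum}[1]{\sum_{\substack{#1}}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Shifted primes and smooth moduli]{The Kubilius model for shifted primes,
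and primes in progressions to smooth moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the prime factors up to $y=x^{1/u}$ of a random
shifted prime $p+a$, $p\le x$, differ from Ford's independent model by
$O(\er^{-\alpha u\log u}+(\log x)^{-A})$ in total variation, for every
$\alpha<35/64$. The earlier range was $\alpha<11/21$. Given a zero-free half-plane
for Dirichlet $L$-functions, the second term becomes $x^{-c}$. The main step is
to show that the primes in a fixed residue class have exponent of distribution
$35/64$ to smooth moduli. Here the best earlier exponent was $21/40$, for
squarefree moduli. The proof combines the dispersion method with Young's large
sieve for rational numbers.
\end{abstract}

\maketitle

{\Large\section{Introduction}}

Fix an integer $a\ne0$ and choose a prime $p$ uniformly from $(|a|+1,x]$.
The small prime factors of $p+a$ occur almost independently of one another.
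How nearly this is so depends on the distribution of the primes in the class $-a$
to moduli that have no large prime factor. In this paper we extend the admissible
range of such moduli to $x^{35/64-\eps}$, and thereby sharpen the total variation
estimate of Ford \cite{Fo}.

\subsection{The model, and earlier work}

Let $\bU_{x,y}$ be the vector of the exponents with which the primes $\ell\le y$
divide $p+a$. Its model is the vector $\bW_y=(W_\ell:\ell\le y)$ of independent
nonnegative integer random variables, where $W_\ell=0$ if $\ell\mid a$, and
\[
\PR(W_\ell\ge j)=\frac1{\phi(\ell^j)}\qquad(j\ge0,\ \ell\nmid a).
\]
We compare the two by means of
$d_{TV}(X,Y)=\sup_E|\PR(X\in E)-\PR(Y\in E)|$, and we always write
\[
u=\frac{\log x}{\log y}.
\]
For a random integer $n\le x$, the corresponding model is that of Kubilius, and
Tenenbaum \cite{Te} bounded the distance by $O_\eps(u^{-u}+x^{-1+\eps})$. The first
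bounds of this kind for shifted primes are due to Barban and Elliott; see
\cite[Ch.~3]{El} and the history in \cite{Go}. Ford related the problem to the
following statement, in which $P^+(q)$ is the largest prime factor of $q$.

\medskip
\noindent\textbf{Hypothesis $Z(\gamma)$.}
For each $\theta<\gamma$ there exists $\delta>0$ such that, for all $a\ne0$ and $B>0$,
\begin{equation}\label{Z}
\ssum{q\le x^\theta,\ (q,a)=1\\ P^+(q)\le x^\delta}
\Big|\pi(x;q,-a)-\frac{\pi(x)}{\phi(q)}\Big|\ll_{a,B,\theta}\frac{x}{(\log x)^B}.
\end{equation}

\medskip
\noindent\textbf{Theorem A} (Ford \cite[Theorem 1]{Fo}).
\emph{If $Z(\gamma)$ holds, $0<\alpha<\gamma$ and $A>0$, then}
\begin{equation}\label{TV}
d_{TV}(\bW_y,\bU_{x,y})\ll_{a,A,\alpha}\er^{-\alpha u\log u}+\frac1{(\log x)^A}
\qquad(2\le y\le x).
\end{equation}

\medskip
Gorodetsky \cite{Go} extended Theorem A to general sequences with a level of
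distribution, recovering the same bound for shifted primes.
The Bombieri--Vinogradov theorem gives $Z(\frac12)$. As noted in \cite{Fo}, the work
of Maynard \cite{Ma} gives $Z(\frac12+\frac1{42})$. For squarefree moduli, the method
of Zhang \cite{Zh} was carried to $\frac12+\frac7{300}$ by Polymath \cite{Po} and to
$\frac12+\frac1{40}$ by Stadlmann \cite{St}. The introduction of \cite{Li} has a recent
account of these results. Larger exponents, such as Pascadi's $\frac58$ \cite{Pa1},
are known when the absolute values in \eqref{Z} are replaced by suitably factorable
weights, but the total variation distance involves arbitrary signs. The
Poisson--Dirichlet law for $p-1$ in the preprint \cite{OA2} is a limit theorem for
the sizes of the largest prime factors, and does not give a bound such as \eqref{TV}.

\subsection{New estimates}

To improve the second term in \eqref{TV} we need information about zeros.

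\medskip
\noindent\textbf{Hypothesis H.}
There is a $\Theta\in[\frac12,1)$ such that no Dirichlet $L$-function vanishes in
the half-plane $\Re s>\Theta$.

\medskip
With $\Theta=\frac78$, this is part of the main theorem of the recent preprint
\cite{OA1}. We keep it as a separate hypothesis so that the first parts of our
theorems rest on refereed work and on Theorem A alone.

\begin{thm}\label{thm:main}
Fix $a\ne0$ and $0<\alpha<\frac{35}{64}$.

(a) For every $A>0$ and all $2\le y\le x$,
\[
d_{TV}(\bW_y,\bU_{x,y})\ll_{a,A,\alpha}\er^{-\alpha u\log u}+\frac1{(\log x)^A}.
\]

(b) Under Hypothesis H there is a $c=c(\alpha,\Theta)>0$ such that, for all $2\le y\le x$,
\[
d_{TV}(\bW_y,\bU_{x,y})\ll_{a,\alpha,\Theta}\er^{-\alpha u\log u}+x^{-c}.
\]
\end{thm}

Since $\frac{35}{64}=\frac12+\frac3{64}$, the excess over $\frac12$ is almost twice
what was known. The bound in (b) has the same shape as Tenenbaum's. It continues
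to improve until $y$ is a power of $\log x$, whereas \eqref{TV} stops improving when
$u$ has order $\log\log x/\log\log\log x$. Ford had remarked that information on real
zeros would reduce the second term in \eqref{TV}. Both parts come from the next theorem.

\begin{thm}\label{thm:level}
(a) Hypothesis $Z(\frac{35}{64})$ is true.

(b) Assume Hypothesis H and let $\theta<\frac{35}{64}$. There are $\delta,c>0$,
depending only on $\theta$ and $\Theta$, such that the left side of \eqref{Z} is
$O_{a,\theta,\Theta}(x^{1-c})$.
\end{thm}

The residue class is fixed here, as in \cite{Ma}. The estimates of \cite{Po,St} are
uniform in the class, which is needed for gaps between primes but not for our problem.

One expects Theorem \ref{thm:main} to hold for all $\alpha<1$, and we have not been
able to prove this. As we explain at the end of Section \ref{sec:main}, it would
imply a form of the Elliott--Halberstam conjecture for very smooth moduli.

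\subsection{Poisson approximation}

For a set $T$ of primes let $\omega(n,T)$ be the number of $\ell\in T$ dividing $n$,
and put $H_1(T)=\sum_{\ell\in T}1/(\ell-1)$ and $H_2(T)=\sum_{\ell\in T}1/\ell^2$.

\begin{cor}
Fix $a\neq 0$, $A>0$ and $0<\alpha<\frac{35}{64}$, and let $2\le y\le x$. Let
$T_1,\dots,T_m$ be disjoint nonempty sets of primes $\ell\le y$ with $\ell\nmid a$, and let
$Z_1,\dots,Z_m$ be independent Poisson variables with means $H_1(T_1),\dots,H_1(T_m)$.
Then
\[
d_{TV}\big((\omega(p+a,T_i))_{i\le m},(Z_i)_{i\le m}\big)\ll_{a,A,\alpha}
\sum_{i=1}^m\frac{H_2(T_i)}{1+H_1(T_i)}+\er^{-\alpha u\log u}+\frac1{(\log x)^A}.
\]
Under Hypothesis H the last term may be replaced by $x^{-c}$.
\end{cor}

\begin{proof}
By \cite[\S5]{Fo}, the sum over $i$ bounds, up to a constant, the distance from
$(Z_i)$ to the counts $\#\{\ell\in T_i:W_\ell\ge1\}$. Now apply Theorem \ref{thm:main}
and the triangle inequality.
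\end{proof}

\subsection{The method}

Most of the work concerns a convolution with one factor of length $N\le x^{1/4}$, and
moduli of size $Q$. We start with the dispersion method. As in \cite{BFI,Zh} we keep
outside Cauchy's inequality a factor of the modulus a little smaller than $N$, and as
in Drappeau \cite{Dr} we set aside the characters of small conductor. This leaves a
sum of Kloosterman fractions, with denominators of size about $Q$, in which a factor
$H=Q^2/x$ must be saved. For general denominators such sums are studied in
\cite{DFI,BC,Pa2}.

Our denominators have divisors $k$ of almost any desired size. We remove $k$ by the
$q$-analogue of van der Corput's method \cite{HB78}, letting the Poisson frequency
take part in the congruence, as Stadlmann \cite{St} does. The new step comes next. We
do not complete any sum. Instead we sum over $k$ and pass to the complementary divisor.
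What remains is a sum over fractions $t/w$ whose coefficients do not depend on the
rest of the denominator, and Young's large sieve for rationals \cite{Yo} applies to it.
The argument succeeds when $NQ^{16}<x^{9-\eps}$, and $N=x^{1/4}$ gives the exponent
$\frac{35}{64}$. The only other sums that arise have essentially three smooth variables,
and for these we follow \cite{FI,Po}.

\subsection{Notation}

We take $x$ to be large. We write $n\sim N$ for $N\le n<2N$, and $X\lap Y$ if
$|X|\ll_\eps x^\eps Y$ for every $\eps>0$. The bounds $\tau(n)\ll_\eps n^\eps$ and
$\sum_{n\le N}(n,t)\le N\tau(|t|)$, $t\ne0$, are used without comment. Put
$e(t)=\er^{2\pi it}$. In a fraction, $\overline n$ is the inverse of $n$ modulo the
denominator. A star restricts a sum to reduced classes or to primitive characters.

If $P^+(n)\le z$, $X\ge1$, and $d$ is the largest divisor of $n$ not exceeding $X$, then
\begin{equation}\label{factor}
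d=n\quad\text{or}\quad d>X/z.
\end{equation}
The function $\psi(t)=(\sin\pi t/\pi t)^2$ is nonnegative, and exceeds $\frac25$ for
$|t|\le\frac12$. Poisson summation gives
\begin{equation}\label{fejer}
\sum_{m\equiv b\ (\mathrm{mod}\ d)}\psi\Big(\frac mM\Big)
=\frac Md\sum_{|h|<d/M}\Big(1-\frac{|h|M}d\Big)e\Big(\frac{hb}d\Big).
\end{equation}

\medskip
{\Large\section{Sums of Kloosterman fractions}}

In this section all size parameters lie between $1$ and $x^{O(1)}$, and $G$ is a
nonzero integer with $|G|\le x^{O(1)}$. The first lemma is \cite[Theorem 1.2]{Yo},
summed over dyadic ranges.

\begin{lem}[Young]\label{young}
Let $\kappa(t,w)$ be supported on pairs of coprime positive integers with $tw\le Z$. Then
\[
\sum_{c\le C}\ \sumstar_{b\bmod c}\bigg|\sum_{(tw,c)=1}\kappa(t,w)
e\Big(\frac{bt\overline w}c\Big)\bigg|^2\ll_\eps(C^2+Z)^{1+\eps}\sum_{t,w}|\kappa(t,w)|^2.
\]
\end{lem}

We need a version with fewer coprimality conditions.

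\begin{lem}\label{young2}
Let $\kappa(t,w)$ be supported on integers $t\ne0$, $w\ge1$ with $|t|w\le Z$. Then
\[
\sum_{c\le C}\ \max_{b:\,(b,c)\mid G}\bigg|\ssum{t,w\\(w,c)=1}\kappa(t,w)
e\Big(\frac{bt\overline w}c\Big)\bigg|^2\lap(C^2+Z)\sum_{t,w}(t,w)\,|\kappa(t,w)|^2.
\]
\end{lem}

\begin{proof}
Changing the sign of $b$ if necessary, we may suppose that $t>0$. If $(b,c)=i$, cancel
$i$ from the fraction and absorb the condition $(w,i)=1$ into $\kappa$. There are
$\lap1$ divisors $i$ of $G$, so we may replace the maximum by a sum over the reduced
classes $b$.

Suppose first that $\kappa$ is supported on coprime pairs. Split the inner sum
according to $j=(t,c)$, at the cost of a factor $\tau(c)$ from Cauchy's inequality.
With $c=jc'$ and $t=jt'$ the phase is $e(bt'\overline w/c')$. The conditions become
$(t'w,c')=1$, because $(w,j)=1$ is automatic. At most $j$ classes $b$ reduce to a given
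class modulo $c'$. So Lemma \ref{young} bounds the whole sum by
\[
\lap\sum_j j\Big(\frac{C^2}{j^2}+\frac Zj\Big)\ssum{t,w\\ j\mid t}|\kappa(t,w)|^2
\lap(C^2+Z)\sum_{t,w}|\kappa(t,w)|^2.
\]

In general, let $X_g$ be the part of the inner sum with $(t,w)=g$. Then
$|\sum_gX_g|^2\lap\sum_gg|X_g|^2$. If $(g,c)>1$ then $X_g=0$. Otherwise $g$ cancels
from $t\overline w$, and the previous case applies.
\end{proof}

The next lemma is the heart of the paper. Note that $CKJV$ is the trivial bound
divided by $H$.

\begin{lem}\label{key}
Suppose that $HK\le V$ and $|\lambda(h,j,v)|\le1$. Put
\[
\cS=\sum_{c\le C}\ \max_{b:\,(b,c)\mid G}\ \sum_{k\sim K}\ \max_{b'\equiv b\ (\mathrm{mod}\ c)}
\bigg|\sum_{1\le h\le H}\ \ssum{j\sim J,\ v\sim V\\(jv,ck)=1}\lambda(h,j,v)\,
e\Big(\frac{b'h\overline{jv}}{ck}\Big)\bigg|.
\]
Then
\[
\cS\lap CKJV\bigg(\frac{HK}V+\Big(\frac{H^2C}{JV^2}\Big)^{1/2}
+\Big(\frac{H^3V}{CK}\Big)^{1/2}\bigg)^{1/2}.
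\]
\end{lem}

\begin{proof}
Let $b_c$ and $b_{c,k}\equiv b_c\pmod c$ attain the maxima. For given $c,k,j$, sort the
pairs $(h,v)$ by the class of $h\overline v$ modulo $k$. Cauchy's inequality in
$c,k,j$ and this class gives
\begin{equation}\label{key-cs}
\cS^2\ll CK^2J\sum_{c,k,j}\ \ssum{h,h',v,v'\\ hv'\equiv h'v\ (\mathrm{mod}\ k)\\ (jvv',ck)=1}
\lambda(h,j,v)\overline{\lambda(h',j,v')}\,
e\bigg(\frac{b_{c,k}\overline j\,(h\overline v-h'\overline{v'})}{ck}\bigg).
\end{equation}
Write $v=gv_1$ and $v'=gv_2$ with $(v_1,v_2)=1$. Since $(g,k)=1$, we may define
integers $t,w$ by
\begin{equation}\label{tw}
hv_2-h'v_1=tk,\qquad w=jgv_1v_2 .
\end{equation}
Then $|t|w\le Z:=16HJV^3/K$. The exponential in \eqref{key-cs} equals
$e(b_ct\overline w/c)$, and the coprimality condition is $(w,ck)=1$.

There are $\lap HV$ solutions of $hv'=h'v$. Thus the terms with $t=0$ contribute
$\lap CKJHV$ to the sum in \eqref{key-cs}. Collecting the other terms according to
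$t$ and $w$, we obtain
\begin{equation}\label{key-off}
\sum_{c\le C}\ \ssum{t\ne0,\ w\\(w,c)=1}\kappa(t,w)\,e\Big(\frac{b_ct\overline w}c\Big),
\end{equation}
where $\kappa$ includes the summation over $k$ and does not depend on $c$. We claim that
\begin{equation}\label{kappa}
\sum_{t\ne0}\sum_w(t,w)\,|\kappa(t,w)|^2\lap H^2JV^2.
\end{equation}

Let $\nu(t,v_1,v_2)$ count the triples $(h,h',k)$ with $1\le h,h'\le H$, $k\sim K$ and
$(k,v_1v_2)=1$ that satisfy the first equation in \eqref{tw}. Each $w$ has $\lap1$
factorizations $jgv_1v_2$, so the left side of \eqref{kappa} is
\begin{equation}\label{kappa2}
\lap\ssum{v_1,v_2<2V\\(v_1,v_2)=1}\ \sum_{t\ne0}(t,v_1)(t,v_2)\,\nu(t,v_1,v_2)^2
\sum_{j<2J}(t,j)\sum_{g<2V/v_2}(t,g).
\end{equation}
The product of the last two sums is $\lap JV/v_2$. Let $(h,h',k)$ be a triple counted by
$\nu(t,v_1,v_2)$. From \eqref{tw} we have
\[
(t,v_1)\mid h,\qquad (t,v_2)\mid h',\qquad (h,k)\mid h'.
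\]
If $(\tilde h,\tilde h',\tilde k)$ is any such triple, then $h\tilde k-\tilde hk$ is
divisible by $v_1$, and its absolute value is at most $2HK\le2V$. It therefore takes
$O(V/v_1)$ values. Each value determines $\tilde k$ modulo $k/(h,k)$, which leaves at
most $(h,k)$ choices for $\tilde k$, and then $\tilde h$ and $\tilde h'$ are determined. Hence
$\nu(t,v_1,v_2)\ll(h,h')V/v_1$. We use this for one factor $\nu$ in \eqref{kappa2} and
write the other as a sum over triples. Given $h,h',v_1,v_2$, there are $\lap1$ choices
for $t\ne0$ and $k$. So \eqref{kappa2} is
\[
\lap JV^2\sum_{h,h'\le H}(h,h')\sum_{v_1,v_2<2V}\frac{(h,v_1)(h',v_2)}{v_1v_2}\lap H^2JV^2,
\]
which proves \eqref{kappa}.

By Cauchy's inequality, Lemma \ref{young2} and \eqref{kappa}, the sum \eqref{key-off} is
$\lap C^{1/2}(C+Z^{1/2})HJ^{1/2}V$. Therefore
\[
\cS^2\lap CK^2J\Big(CKJHV+C^{3/2}HJ^{1/2}V+C^{1/2}H^{3/2}JV^{5/2}K^{-1/2}\Big),
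\]
and this is the stated bound.
\end{proof}

\medskip
{\Large\section{Convolutions with a short factor}\label{sec:II}}

In Sections \ref{sec:II}--\ref{sec:level} we work with the class $a$ in place of $-a$.
We fix $\theta$ and $\eta$ with
\begin{equation}\label{eta}
\theta>\tfrac12,\qquad 0<\eta\le10^{-4},\qquad\theta+4\eta\le\tfrac{35}{64},
\end{equation}
and let implied constants depend on $a,\theta,\eta$. Put
\[
z=x^\eta,\qquad\cQ=\{q\le x^\theta:\ P^+(q)\le z,\ (q,a)=1\}.
\]
For $q\in\cQ$ define
\[
\fv_q(n)=\frac1{\phi(q)}\ssum{\chi\bmod q\\ \operatorname{cond}\chi\le z}
\chi(n)\overline{\chi(a)},\qquad
\fu_q(n)=\mathbf 1_{n\equiv a\ (\mathrm{mod}\ q)}-\fv_q(n),
\]
and $\Delta(f;q)=\sum_nf(n)\fu_q(n)$. Thus $\fu_q$ is the same character sum as $\fv_q$,
taken over the conductors exceeding $z$. At most $z\tau(q)$ characters occur in $\fv_q$, so
\begin{equation}\label{v-triv}
\fv_q(n)\lap z/q.
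\end{equation}

\begin{lem}\label{typeII}
Let $z\le N\ll x^{1/4}$. Suppose that $\alpha_m$ is supported on $1\le m\ll x/N$, that
$\beta_n$ is supported on $n\sim N$, and that $|\alpha_m|,|\beta_n|\le1$. Then
\[
\sum_{q\in\cQ}|\Delta(\alpha*\beta;q)|\lap xz^{-1/2}.
\]
\end{lem}

\begin{proof}
Write $q=rs$, where $r$ is the largest divisor of $q$ not exceeding $N/z$. It is enough
to bound the part $\Sigma$ of the sum with $r\sim R$ and $s\sim S$, where $R,S$ are powers
of $2$. By \eqref{factor} we may assume that
\begin{equation}\label{RS}
R\le N/z,\qquad NS\ll x^\theta z^2,\qquad\text{and either } S=1\text{ or }R\gg N/z^2.
\end{equation}
Choose $M\asymp x/N$ so that $\alpha_m=0$ for $m>M/2$. There are numbers
$|\zeta_{r,s}|\le1$, which vanish unless $rs\in\cQ$, such that
\[
\Sigma=\sum_{r\sim R}\sum_m\alpha_mg_r(m),\qquad
g_r(m)=\sum_{s\sim S}\zeta_{r,s}\sum_n\beta_n\fu_{rs}(mn).
\]
For a periodic function $F$ on $\ZZ$, let $\langle F\rangle$ be its mean value and put
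\[
\cE(F)=\sum_{m\in\ZZ}\psi(m/M)F(m)-M\langle F\rangle .
\]
Cauchy's inequality gives
\[
\Sigma^2\lap RM\sum_{r\sim R}\Big(M\langle|g_r|^2\rangle+\cE(|g_r|^2)\Big).
\]
As $R\le N/z$, the lemma will follow from the two estimates
\begin{equation}\label{goals}
\sum_{r\sim R}\langle|g_r|^2\rangle\lap N+\frac{N^2}{Rz},\qquad
\sum_{r\sim R}\cE(|g_r|^2)\lap x.
\end{equation}

\emph{Step 1: the mean values.}
Put $B_q(\chi)=\sum_{(n,q)=1}\beta_n\chi(n)$. Expand $g_r$ in characters. Characters
induced by different primitive characters are orthogonal, so
\[
\langle|g_r|^2\rangle\le\sum_{f>z}\ \sumstar_{\chi\bmod f}
\bigg(\ssum{s\sim S\\ f\mid rs}\frac{|B_{rs}(\chi)|}{\phi(rs)}\bigg)^2 .
\]
The sum of $1/\phi(rs)$ over these $s$ is $\lap1/[f,r]\le1/\max(f,R)$. If $rs=fk$ then
$B_{rs}(\chi)=B_k(\chi)$. By Cauchy's inequality and the classical large sieve
\cite[\S27]{Da},
\[
\sum_{r\sim R}\langle|g_r|^2\rangle\lap\sum_{k\le x}\frac1k\sum_{z<f\le x}\frac1{f\max(f,R)}
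\sumstar_{\chi\bmod f}|B_k(\chi)|^2\lap\max_{F\ge z}\frac{(F^2+N)N}{F\max(F,R)}.
\]
This gives the first estimate in \eqref{goals}.

\emph{Step 2: the easy error terms.}
Expand $|g_r|^2$ as a sum over $s,s',n_1,n_2$, and write each $\fu$ as an indicator
function minus $\fv$. By \eqref{fejer}, $|\cE(F)|\le1$ whenever $F$ is the indicator
function of a residue class. A character modulo $q$ induced by $\chi$ equals
$\chi(m)\sum_{d\mid(m,q)}\mu(d)$. Hence $m\mapsto\fv_q(mn)$ is a linear combination of
such indicator functions, and the absolute values of the coefficients have sum
$\lap z^2/q$. Two residue classes meet in a residue class or not at all. So the terms
containing at least one $\fv$ contribute
\[
\lap RS^2N^2\cdot\frac{z^4}{RS}\ll x^{\theta+1/4}z^6\le x
\]
to the second sum in \eqref{goals}. In the remaining terms, $\cE$ is applied to the
indicator function of the system
\begin{equation}\label{system}
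mn_1\equiv a\pmod{rs},\qquad mn_2\equiv a\pmod{rs'}.
\end{equation}
We have $mn\ne a$ for $n\sim N$, because $N>|a|$. Thus the terms with $n_1=n_2$ contribute
at most
\[
\sum_{n\sim N}\bigg(\sum_{m\in\ZZ}\psi(m/M)\,\tau(|mn-a|)^3+\sum_{r,s,s'}\frac M{r[s,s']}\bigg)\lap x.
\]
If $S=1$, the modulus of \eqref{system} is $r\le M$, and $\cE$ vanishes by \eqref{fejer}.
From now on we suppose that $n_1\ne n_2$ and $R\gg N/z^2$.

\emph{Step 3: passage to Kloosterman fractions.}
Write $s=ds_1$ and $s'=ds_2$ with $(s_1,s_2)=1$, and put $q_0=rd$. The system
\eqref{system} is soluble exactly when
\[
n_1-n_2=lq_0\ \text{ for some }l\in\ZZ,\qquad(n_2,q_0s_2)=1,\qquad(n_1,s_1)=1,
\]
and its solutions then form one class $m_0$ modulo $q_0s_1s_2$. Since $0<rd|l|<N$, there
are $\lap N$ triples $(r,d,l)$. Fix one and call its contribution $\cR$. It remains to
show that
\begin{equation}\label{R-goal}
\cR\lap M.
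\end{equation}
Now $n_2$ is determined by $n_1$, and $s_1,s_2\sim S_1:=S/d$. Put
\[
Q=NS_1\ll x^\theta z^2,\qquad H=4NS_1^2/M\asymp Q^2/x.
\]
By \eqref{fejer}, the value of $\cE$ at the system \eqref{system} is
\begin{equation}\label{E-sum}
\frac M{q_0s_1s_2}\sum_{1\le|h|\le H}\max\Big(0,1-\frac{|h|M}{q_0s_1s_2}\Big)
e\Big(\frac{hm_0}{q_0s_1s_2}\Big).
\end{equation}
In particular we may assume that $H\ge1$.

Given $n_1$ and $s_2$ with $(n_2,q_0s_2)=1$, choose $m_1$ with
$m_1n_2\equiv a\pmod{q_0s_2}$ and set
\[
b(n_1,s_2)=\frac{m_1n_1-a}{q_0}.
\]
This is an integer, and its class modulo $n_1s_2$ does not depend on the choice of $m_1$.
Also $n_2b(n_1,s_2)\equiv al\pmod{n_1s_2}$. Consequently
\begin{equation}\label{b-props}
\big(b(n_1,s_2),n_1s_2\big)\mid al,\qquad
b(n_1,s_2)\equiv b(n_1,s_3)\pmod{n_1s_3}\quad\text{if }s_3\mid s_2.
\end{equation}
We may take $m_1=m_0$, and then $b(n_1,s_2)$ is a multiple of $s_1$. Since
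$(s_1,n_1s_2)=1$, it follows that
\[
\frac{m_0}{q_0s_1s_2}\equiv\frac{b(n_1,s_2)\overline{s_1}}{n_1s_2}
+\frac a{n_1q_0s_1s_2}\pmod1 .
\]
Dropping the last fraction changes \eqref{E-sum} by $O(1/x)$, and so changes $\cR$ by
$O(NS_1^2/x)=O(M)$. We separate $s_2$ from $h$ and $s_1$ in \eqref{E-sum} with the formula
\[
\max(0,1-\xi)=\frac1{2\pi i}\int_{\Re w=1/\log x}\frac{\xi^{-w}\,dw}{w(w+1)}\qquad(\xi>0).
\]
As $q_0\gg N/z^2$, we find that $\cR\lap M+Mz^2\cR'/(NS_1^2)$, where
\[
\cR'=\sum_{n_1,s_2}\bigg|\sum_{1\le h\le H}\ \ssum{s_1\sim S_1\\(s_1,n_1s_2)=1}\lambda(h,s_1)\,
e\Big(\pm\frac{b(n_1,s_2)h\overline{s_1}}{n_1s_2}\Big)\bigg|
\]
for one choice of the sign and some $|\lambda(h,s_1)|\le1$. Here $n_1\sim N$, $s_2\sim S_1$,
$(n_2,q_0s_2)=1$ and $P^+(s_1s_2)\le z$. The coefficient $\lambda$ contains the factor
$\zeta_{r,ds_1}$, but $r$ and $d$ are fixed, so it does not depend on $n_1$ or $s_2$.

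\emph{Step 4: use of Lemma \ref{key}.}
Put
\[
V_0=N^{1/2}H^{3/2}z^8,\qquad K_0=V_0/(Hz^5).
\]
Then $1\le K_0\le V_0\le S_1$, the last inequality because
$(V_0/S_1)^2\ll N^3Q^4z^{16}/x^3\ll x^{-1/16}z^{24}$.
Write $s_1=jv$, where $v$ is the largest divisor of $s_1$ not exceeding $V_0$. Likewise write
$s_2=s_3k$, where $k$ is the largest divisor of $s_2$ not exceeding $K_0$. By \eqref{factor},
$\cR'$ is at most the sum of $\lap1$ pieces with $j\sim J$, $v\sim V$, $k\sim K$, where
\[
V_0/z\ll V\le V_0,\qquad K_0/z\ll K\le K_0,\qquad JV\asymp S_1.
\]
Put $c=n_1s_3$, so that $c\le C:=4Q/K$. Each $c$ arises from at most $\tau(c)$ pairs
$(n_1,s_3)$. By \eqref{b-props}, each piece is therefore $\lap\cS$, where $\cS$ is a sum as
in Lemma \ref{key} with $G=al$. We have
\[
\frac{HK}V\ll z^{-4},\qquad
\frac{H^2C}{JV^2}\asymp\frac{H^2N}{KV}\ll\frac{H^3Nz^7}{V_0^2}=z^{-9},
\]
and, by \eqref{eta},
\[
\Big(\frac{H^3V}{CK}\Big)^2\ll\frac{NH^9z^{16}}{Q^2}\asymp\frac{NQ^{16}z^{16}}{x^9}
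\ll x^{16\theta-35/4}z^{48}\le z^{-16}.
\]
In particular $HK\le V$. Since $CKJV\asymp NS_1^2$, Lemma \ref{key} gives
$\cR'\lap NS_1^2/z^2$. This proves \eqref{R-goal}, and with it the lemma.
\end{proof}

\medskip
{\Large\section{Convolutions with three smooth factors}}

The argument in this section is that of \cite[\S7]{Po}, which goes back to \cite{FI}. We
give it in full because we need a power saving, and moduli that need not be squarefree.
For $\bh\in\ZZ^3$ and $(b,q)=1$ let
\[
F_q(\bh,b)=\ssum{n_1,n_2,n_3\bmod q\\ n_1n_2n_3\equiv b\ (\mathrm{mod}\ q)}
e\Big(\frac{h_1n_1+h_2n_2+h_3n_3}q\Big).
\]
By the Chinese remainder theorem,
\begin{equation}\label{crt}
F_{qq'}(\bh,b)=F_q(\bh,b\overline{q'}^{\,3})\,F_{q'}(\bh,b\overline q^{\,3})\qquad((q,q')=1).
\end{equation}
Put $\Kl(n;q)=F_q((1,1,1),n)/q$ if $(n,q)=1$, and $\Kl(n;q)=0$ otherwise.

\begin{lem}\label{deligne}
Let $p$ be a prime not dividing $bb'$, and let $h\in\ZZ$. Then
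\[
\sum_{n\bmod p}\Kl(bn;p)\overline{\Kl(b'n;p)}\,e\Big(\frac{hn}p\Big)\ll p^{1/2}(h,p)^{1/2},
\qquad\sum_{n\bmod p}\Kl(bn;p)\,e\Big(\frac{hn}p\Big)\ll p^{1/2}.
\]
The second sum equals $-1/p$ when $p\mid h$.
\end{lem}

\begin{proof}
For $p\mid h$ the first estimate follows from Deligne's bound $|\Kl(n;p)|\le3$. For
$p\nmid h$ it is the correlation estimate for hyper-Kloosterman sums in \cite[\S6]{Po}; see
also the appendix to \cite{FI} by Birch and Bombieri. In the second sum, open $\Kl$ and sum
over $n_3$. The result is $-1/p$ if $p\mid h$, and otherwise it is $-1/p$ plus a classical
Kloosterman sum, to which Weil's bound applies.
\end{proof}

\begin{lem}\label{Kl-bilinear}
Let $1\le S\le K\le x$ and $1\le Z\le x^{O(1)}$. Let $k$ run over a set of squarefree integers
$k\le K$ with $P^+(k)\le z$, and let $(b_k,k)=1$. Then, for any complex $\lambda(n)$,
\[
\sum_k\bigg|\sum_{|n|\le Z}\lambda(n)\Kl(b_kn;k)\bigg|\lap
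z^{1/2}K\Big(\frac ZS+(KS)^{1/2}\Big)^{1/2}\Big(\sum_n|\lambda(n)|^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Write $k=rs$, where $s$ is the largest divisor of $k$ not exceeding $S$. By \eqref{factor},
$r\le Kz/S$. By Cauchy's inequality in $r$ and $n$, the square of the left side is
\[
\ll\frac{Kz}S\sum_n|\lambda(n)|^2\cdot\sum_{r,s,s'}\bigg|\sum_{n\in\ZZ}\psi\Big(\frac n{2Z}\Big)
\Kl(b_{rs}n;rs)\overline{\Kl(b_{rs'}n;rs')}\bigg|.
\]
Apply \eqref{fejer} to the innermost sum, with the squarefree modulus $d=r[s,s']\le KS$.
By \eqref{crt} and Lemma \ref{deligne}, the complete sum with frequency $h$ is
$\lap d^{1/2}(h,d)^{1/2}$, and for $h=0$ it is $\lap r(s,s')$. So the innermost sum is
\[
\lap Z\frac{(s,s')}{[s,s']}+d^{1/2}\le Z\frac{(s,s')}{s'}+(KS)^{1/2}.
\]
Summing over $s'\le S$ and over at most $K$ pairs $(r,s)$ gives $\lap KZ+(KS)^{3/2}$.
\end{proof}

\begin{lem}\label{typeIII}
Let $N_1,N_2,N_3\ge1$ with $X:=N_1N_2N_3\ll x$. Let $f_i$ be a smooth function supported on
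$[N_i/2,2N_i]$, with $f_i^{(j)}\lap(z^2/N_i)^j$ for each fixed $j\ge0$. Let $\alpha_m$ be
supported on $m\ll z^2$, with $|\alpha_m|\le1$. Then
\[
\sum_{q\in\cQ}|\Delta(\alpha*f_1*f_2*f_3;q)|\lap x/z.
\]
\end{lem}

\begin{proof}
Write $q=q_0q_1$, where $q_0$ is squarefull, $q_1$ is squarefree and $(q_0,q_1)=1$. By
\eqref{v-triv}, each modulus contributes $\lap xz/q$. The reciprocals of the squarefull
numbers exceeding $z^4$ have sum $O(z^{-2})$. We may therefore assume that $q_0\le z^4$,
and also that $q\sim Q$ for some $Q\le x^\theta$.

Put $f=f_1*f_2*f_3$. For $(b,q)=1$, Poisson summation gives
\[
\sum_{n\equiv b\ (\mathrm{mod}\ q)}f(n)=\sum_{\bh\in\ZZ^3}F_q(\bh,b)
\prod_{i=1}^3\int_0^{2N_i/Q}f_i(q\xi_i)e(-h_i\xi_i)\,d\xi_i.
\]
The terms with $h_1h_2h_3=0$ do not depend on $b$. Let $E_q(b)$ be the sum of the other
terms, and let $b_q$ maximize $|E_q(b)|$. The function $b\mapsto\fu_q(mb)$ is supported on
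the reduced classes and has sum zero, and its absolute values have sum $\lap z$. Hence
\begin{equation}\label{Delta-E}
\Delta(\alpha*f;q)\lap z^3|E_q(b_q)|.
\end{equation}

Repeated integration by parts allows us to restrict $E_q$ to $0<|h_i|\le H_i:=Qz^3/N_i$,
with an error $O(1/x)$. We may suppose that every $H_i\ge1$. Put $Z=H_1H_2H_3=Q^3z^9/X$.
For some real $\xi_1,\xi_2,\xi_3$ we have
\begin{equation}\label{E-F}
\sum_q|E_q(b_q)|\lap1+\frac X{Q^3}\sum_q\Big|\sum_{\bh}e(-h_1\xi_1-h_2\xi_2-h_3\xi_3)F_q(\bh,b_q)\Big|.
\end{equation}
Split the inner sum according to $g=(h_1h_2h_3,q_1)$, and write $q_1=gk$. If a prime $p$
divides one, two or three of the $h_i$, then $F_p(\bh,b)$ equals $1$, $1-p$ or $(p-1)^2$
respectively. So \eqref{crt} gives
\[
F_q(\bh,b_q)=F_{q_0}(\bh,b_0)\,F_g(\bh,1)\,k\Kl(b'h_1h_2h_3;k),\qquad
|F_g(\bh,1)|\le\frac1g\prod_{i=1}^3(h_i,g),
\]
where the reduced classes $b_0\bmod q_0$ and $b'\bmod k$ depend only on $q$ and $g$. There are
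at most $z^8$ pairs $(q_0,b_0)$, and $|F_{q_0}|\le z^8$.

Fix $q_0,b_0,g$, and collect the $\bh$ according to $n=h_1h_2h_3$, which is a multiple of $g$.
The condition $(n,k)=1$ is enforced by $\Kl$. Apart from the factor $k\le K:=2Q/g$, we obtain
a sum as in Lemma \ref{Kl-bilinear}, with
\[
\sum_n|\lambda(n)|^2\lap\frac{z^{16}}{g^2}\prod_{i=1}^3\ \sum_{0<|h|\le H_i}(h,g)^2\lap z^{16}gZ.
\]
Take $S=\min(K,x^{1/5})$ in that lemma. The second term on the right of \eqref{E-F} is then
\begin{align*}
&\lap z^{17}\frac X{Q^3}\sum_{g\le2Q}\frac{Q^2}{g^2}(gZ)^{1/2}
\Big(\Big(\frac{gZ}Q\Big)^{1/2}+\frac{Z^{1/2}}{x^{1/10}}+Q^{1/4}x^{1/20}\Big)\\
&\lap z^{26}\big(Q^{3/2}+Q^2x^{-1/10}+Q^{3/4}x^{11/20}\big)\ll z^{26}x^{159/160}.
\end{align*}
The lemma now follows from \eqref{Delta-E}, since $z^{30}\le x^{1/160}$.
\end{proof}

\medskip
{\Large\section{The proof of Theorem \ref{thm:level}}\label{sec:level}}

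We may assume that $\frac12<\theta<\frac{35}{64}$. Choose $\eta$ satisfying \eqref{eta}, and
for part (b) require also that $\eta\le(1-\Theta)/2$. We take $\delta=\eta$.

Let $f\lap1$ be supported on $n\ll x$. By \eqref{v-triv} and the divisor bound,
\begin{equation}\label{trivial}
\sum_{q\in\cQ}|\Delta(f;q)|\lap z\sum_n|f(n)|+x^\theta,
\end{equation}
where the last term accounts for $n=a$. We first show that
\begin{equation}\label{Lambda}
\sum_{q\in\cQ}\Big|\sum_{n\le X}\Lambda(n)\fu_q(n)\Big|\lap xz^{-1/2}\qquad(2\le X\le x).
\end{equation}

Let $\mu_0$ be the restriction of $\mu$ to $[1,x^{1/5}]$. Heath-Brown's identity \cite{HB82}
states that, on $[1,x]$,
\[
\Lambda=\sum_{j=1}^5(-1)^{j-1}\binom5j\,\mu_0^{*j}*1^{*(j-1)}*\log .
\]
Take a smooth $\rho$ supported on $[\frac12,2]$ with $\sum_{i\ge0}\rho(t/2^i)=1$ for $t\ge1$,
and decompose each factor with it. On $[1,x]$ this expresses $\Lambda$ as a combination, with
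bounded coefficients, of $\lap1$ convolutions $f_1*\cdots*f_k$. Here $k\le10$, each $f_i$ is
supported on $[N_i/2,2N_i]$ with $N_i\ge1$, and $N_1\cdots N_k\le2^{10}x$. If $N_i>2x^{1/5}$,
then $f_i(t)$ is $\rho(t/N_i)$ or $\rho(t/N_i)\log t$.

For $n\ll x$ and $\sigma=1/\log x$, Perron's formula gives
\[
\mathbf 1_{n\le X}=\frac1{2\pi i}\int_{\sigma-iz^2}^{\sigma+iz^2}\Big(\frac Xn\Big)^w\frac{dw}w
+O\Big(\frac1{1+z^2|\log(X/n)|}\Big).
\]
By \eqref{trivial}, the error term contributes $\lap x/z$ to \eqref{Lambda}. We may thus drop
the condition $n\le X$, after multiplying each $f_i(t)$ by $t^{-w}$ with $|w|\ll z^2$.

Call $i$ large if $N_i>6x^{1/4}$, and small otherwise. At most three indices are large,
because $6^4>2^{10}$. There are two cases.

Suppose that the product of the $N_i$ over the small indices is at least $z^2$. Then either
one of these $N_i$ lies in $[z^2,6x^{1/4}]$, or some product of them lies in $[z^2,z^4]$. Let
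$\beta$ be the convolution of the corresponding factors and $\alpha$ that of the others. Both
are $\lap1$. After dividing the support of $\beta$ into $O(1)$ dyadic intervals, we can apply
Lemma \ref{typeII}.

Otherwise, the convolution $\alpha$ of the small factors is supported on $m\ll z^2$, and we
can apply Lemma \ref{typeIII}. If there are fewer than three large factors, we add copies of
$\rho$, whose restriction to the positive integers is the identity for convolution. This
proves \eqref{Lambda}.

We remove the higher prime powers by \eqref{trivial}, and then partial summation gives
$\sum_{q\in\cQ}|\sum_{p\le x}\fu_q(p)|\lap xz^{-1/2}$. In $\sum_{p\le x}\fv_q(p)$, replace each
character by the primitive character that induces it. This causes an error $\lap z/q$, and
the principal character now gives $\pi(x)/\phi(q)$. Therefore
\[
\sum_{q\in\cQ}\Big|\pi(x;q,a)-\frac{\pi(x)}{\phi(q)}\Big|\ll xz^{-1/3}
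+(\log x)\sum_{1<f\le z}\frac1{\phi(f)}\ \sumstar_{\chi\bmod f}\Big|\sum_{p\le x}\chi(p)\Big|.
\]
The last term is $O_B(x/(\log x)^B)$ for every $B$, by the estimate for primitive characters
in the proof of the Bombieri--Vinogradov theorem \cite[\S28]{Da} and partial summation. This
proves (a). Under Hypothesis H, the explicit formula \cite[\S19]{Da} shows that each sum
over $p$ is $\lap x^\Theta$. The last term is then $\lap zx^\Theta\le x/z$, and (b) follows
with $c=\eta/3$. \qed

\medskip
{\Large\section{The proof of Theorem \ref{thm:main}}\label{sec:main}}

Part (a) follows from Theorem \ref{thm:level}(a) and Theorem A.

For (b) it will remain to treat large $u$, where a few factors of $\log x$ do no harm. One could
use the general bounds in \cite{Go}, but a direct argument is short. Fix
$\alpha<\theta_1<\theta<\frac{35}{64}$, and take $\delta\le\theta-\theta_1$ as in Theorem
\ref{thm:level}(b).

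If $(\theta_1-\alpha)u\log u\le6\log\log x$, then $\er^{-\alpha u\log u}\ge(\log x)^{-A}$ with
$A=6\alpha/(\theta_1-\alpha)$, and (b) follows from (a). Also, the distance is nondecreasing in
$y$, and $u\log u\ge\frac14\log x$ when $y=(\log x)^3$. So the result for smaller $y$ follows
from the result for $y=(\log x)^3$, provided that $c\le\alpha/4$. We may therefore assume that
\begin{equation}\label{range}
y\ge(\log x)^3,\qquad(\theta_1-\alpha)u\log u>6\log\log x.
\end{equation}
In particular $u$ is large and $y\le x^\delta$.

Let $\mathcal D$ be the set of $d\ge1$ with $P^+(d)\le y$ and $(d,a)=1$. Let $m_1$ be the largest
divisor of $p+a$ composed of primes up to $y$, and let $m_2=\prod_{\ell\le y}\ell^{W_\ell}$.
These random integers lie in $\mathcal D$, and $d_{TV}(\bW_y,\bU_{x,y})=d_{TV}(m_1,m_2)$. For
$d\in\mathcal D$ we have $\PR(d\mid m_2)=1/\phi(d)$ and
\[
r_d:=\PR(d\mid m_1)-\PR(d\mid m_2)=\frac{\pi(x;d,-a)}{\pi(x)}-\frac1{\phi(d)}
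+O\Big(\frac1{\pi(x)}\Big).
\]

Let $F$ be the indicator function of any set of positive integers, and put $\lambda=\mu*F$, so
that $|\lambda(d)|\le\tau(d)$. With $X=x^{\theta_1}$, define
$F_X(m)=\sum_{d\mid m,\,d\le X}\lambda(d)$. This equals $F(m)$ if $m\le X$. If $m\in\mathcal D$
and $m>X$, then every divisor $d\le X$ of $m$ divides some divisor $k$ of $m$ with $X<k\le Xy$.
Hence, with $\tau_3=1*\tau$,
\[
|F(m)-F_X(m)|\le2\ssum{k\mid m\\ X<k\le Xy}\tau_3(k)\qquad(m\in\mathcal D).
\]
Take expectations at $m_1$ and at $m_2$, and note that $Xy\le x^\theta$. We obtain
\[
d_{TV}(m_1,m_2)\le4\ssum{k\in\mathcal D\\ k>X}\frac{\tau_3(k)}{\phi(k)}
+2\ssum{d\in\mathcal D\\ d\le x^\theta}\tau_3(d)|r_d|.
\]
By Theorem \ref{thm:level}(b), the second sum is $O(x^{-c})$ for some $c>0$. For the first we use
Rankin's trick with $\sigma=(\log u)/\log y$, which is at most $\frac13$ by \eqref{range}. By
convexity, $\ell^\sigma\le1+u(\log\ell)/\log y$ for $\ell\le y$. So, by Mertens' estimates, the
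first sum is at most
\[
X^{-\sigma}\prod_{\ell\le y}\Big(1+\frac{3\ell^\sigma}\ell+O(\ell^{-4/3})\Big)
\ll(\log x)^3\er^{-\theta_1u\log u+O(u)}\ll\er^{-\alpha u\log u},
\]
where the last step uses \eqref{range}. This completes the proof. \qed

\medskip
\noindent\textbf{Remark.}
The passage from progressions to total variation can be reversed. Each fixed moment of
$\tau(m_1)$ and of $\tau(m_2)$ is at most a power of $\log x$, so H\"older's inequality gives
\[
\sum_{d\in\mathcal D}|r_d|\le\sum_m\tau(m)\big|\PR(m_1=m)-\PR(m_2=m)\big|
\ll_\eps(\log x)^{O_\eps(1)}d_{TV}(\bW_y,\bU_{x,y})^{1-\eps}.
\]
Suppose that \eqref{TV} holds for some $\alpha$ and all $A$, and choose $y$ so that
$u\log u=A\log\log x$. The right side is then at most $(\log x)^{-(1-\eps)\alpha A+O_\eps(1)}$.
On the other hand, the usual estimates for smooth numbers show that the sum of $1/\phi(d)$ over
$d\in\mathcal D$ with $d\sim x^\theta$ is $(\log x)^{-\theta A+o(1)}$. For $\theta<\alpha$ and
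large $A$, the primes are therefore equidistributed in the class $-a$ on average over these
moduli, with a saving of a large power of $\log x$. Thus any increase of $\alpha$ beyond
$\frac{35}{64}$ requires a corresponding advance on primes in progressions.

\begin{thebibliography}{99}

\bibitem{BC} S. Bettin and V. Chandee, \emph{Trilinear forms with Kloosterman fractions},
Adv. Math. \textbf{328} (2018), 1234--1262.

\bibitem{BFI} E. Bombieri, J. B. Friedlander and H. Iwaniec, \emph{Primes in arithmetic
progressions to large moduli}, Acta Math. \textbf{156} (1986), 203--251.

\bibitem{Da} H. Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, 2000.

\bibitem{Dr} S. Drappeau, \emph{Sums of Kloosterman sums in arithmetic progressions, and the
error term in the dispersion method}, Proc. Lond. Math. Soc. \textbf{114} (2017), 684--732.

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bilinear forms with Kloosterman
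fractions}, Invent. Math. \textbf{128} (1997), 23--43.

\bibitem{El} P. D. T. A. Elliott, \emph{Probabilistic number theory I}, Springer, 1979.

\bibitem{Fo} K. Ford, \emph{Poisson approximation of prime divisors of shifted primes},
arXiv:2408.03803.

\bibitem{FI} J. B. Friedlander and H. Iwaniec, \emph{Incomplete Kloosterman sums and a divisor
problem}, with an appendix by B. J. Birch and E. Bombieri, Ann. of Math. \textbf{121} (1985),
319--350.

\bibitem{Go} O. Gorodetsky, \emph{A Kubilius model for sieve-theoretic sequences},
arXiv:2608.14190.

\bibitem{HB78} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions},
Invent. Math. \textbf{47} (1978), 149--170.

\bibitem{HB82} D. R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized
Vaughan identity}, Canad. J. Math. \textbf{34} (1982), 1365--1377.

\bibitem{Li} R. Li, \emph{Primes in arithmetic progressions to large moduli and refinements of
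Harman's sieve}, arXiv:2602.20917.

\bibitem{Ma} J. Maynard, \emph{Primes in arithmetic progressions to large moduli I: Fixed
residue classes}, Mem. Amer. Math. Soc. (2025); arXiv:2006.06572.

\bibitem{OA1} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane
$\Re s>7/8$}, preprint, 30 September 2026, \url{https://github.com/openai/math}.

\bibitem{OA2} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint,
24 September 2026, \url{https://github.com/openai/math}.

\bibitem{Pa1} A. Pascadi, \emph{On the exponents of distribution of primes and smooth numbers},
arXiv:2505.00653.

\bibitem{Pa2} A. Pascadi, \emph{Sums of Kloosterman fractions and applications},
arXiv:2611.34917.

\bibitem{Po} D. H. J. Polymath, \emph{New equidistribution estimates of Zhang type},
Algebra Number Theory \textbf{8} (2014), 2067--2199.

\bibitem{St} J. Stadlmann, \emph{On primes in arithmetic progressions and bounded gaps between
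many primes}, Adv. Math. (2025); arXiv:2309.00425.

\bibitem{Te} G. Tenenbaum, \emph{Crible d'\'Eratosth\`ene et mod\`ele de Kubilius}, Number
theory in progress, Vol. 2, de Gruyter, 1999, 1099--1129.

\bibitem{Yo} M. P. Young, \emph{The large sieve for self-dual Eisenstein series of varying
levels}, Acta Arith. (2024), doi:10.4064/aa230213-1-1; arXiv:2208.03358.

\bibitem{Zh} Y. Zhang, \emph{Bounded gaps between primes}, Ann. of Math. \textbf{179} (2014),
1121--1174.

\end{thebibliography}

\end{document}
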